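\documentclass{amsart}
\usepackage{amsmath,amssymb,esint,stmaryrd}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Zq}{\tfrac1q\mathbb{Z}}
\newcommand{\Si}{\mathcal{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Hm}{\mathsf{H}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ord}{\operatorname{ord}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\br}[1]{\llbracket #1\rrbracket}

\title[Smooth rectifiability up to codimension three]{Smooth Rectifiability, up to Codimension Three, of the Singular Set of Harmonic Maps into Buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

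\begin{document}

\begin{abstract}
Gromov and Schoen proved that a harmonic map from an $m$-dimensional domain into a locally finite Euclidean building is regular away from a set of codimension $2$, and Dees proved that on Euclidean domains this set is $(m-2)$-rectifiable. We show that it is covered by countably many $C^\infty$ submanifolds of dimension $m-2$, apart from a set of Hausdorff dimension at most $m-3$. The domain may be any Riemannian manifold, and the building need not be locally finite. The proof constructs Puiseux expansions of the differential to all orders. Its main tool is an almost convexity inequality for the distance from a multivalued harmonic $1$-form to a branched model.
\end{abstract}

\maketitle

\section{Introduction}

The proof of $p$-adic superrigidity in \cite{GS} rests on a regularity theorem for harmonic maps $u$ into $F$-connected complexes, a class which contains the locally finite Euclidean buildings. Near most points, $u$ takes its values in a single flat. The remaining points form the singular set $\Si(u)$, and Gromov and Schoen show that it has codimension at least $2$. Sun \cite{Su} extends this bound to $\R$-trees, and Breiner, Dees and Mese \cite{BDM} extend it to all Euclidean buildings.

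A dimension bound says little about the shape of $\Si(u)$. Following work of Alper \cite{Al} on trees, Dees \cite{D} proves that $\Si(u)$ is countably $(m-2)$-rectifiable when the domain lies in $\R^m$ and the target is $F$-connected. The singular strata are also rectifiable, by Breiner and Dees \cite{BD} and, for DM-complexes, by Stoner and Sun \cite{SS}. These theorems cover $\Si(u)$ by $C^1$ submanifolds up to a set of $\mathcal H^{m-2}$ measure zero. Near triple junctions of maps into trees, Ognibene and Velichkov \cite{OV} obtain $C^{1,\alpha}$ regularity.

We replace $C^1$ by $C^\infty$, lower the dimension of the uncovered set to $m-3$, and allow general domains and buildings.

\begin{theorem}\label{thm:main}
Let $\Omega$ be a smooth Riemannian manifold of dimension $m\geq3$. Let $X$ be a complete Euclidean building, not necessarily locally finite, or a geodesically complete $F$-connected complex. If $u:\Omega\to X$ is harmonic, then $\Si(u)$ is contained in the union of countably many embedded $C^\infty$ submanifolds of dimension $m-2$ and a set of Hausdorff dimension at most $m-3$. If $m=3$, all of $\Si(u)$ lies in countably many smooth curves.
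\end{theorem}

In the next theorem, $\A(u)$ is the set of points where $u$ has order greater than $1$. The differential of $u$ is defined up to the Weyl group, so it is a multivalued $1$-form $\omega_u$, as in \cite{KNPS}. An expansion of degree $\gamma$ at $x$ approximates $\omega_u$ on $B_r(x)$, with root mean square error $o(r^{\gamma-1})$, by differentials $dv_1,\dots,dv_Q$. The $v_i$ are real parts of polynomials in $z^{1/Q!},\bar z,y$, where $(z,y)$ are Fermi coordinates along a smooth submanifold $\{z=0\}$ of codimension $2$. The precise notion is Definition \ref{def:exp}.

\begin{theorem}\label{thm:exp}
Let $u:\Omega\to X$ be a nonconstant harmonic map from a connected Riemannian manifold of dimension $m\ge3$ into a complete Euclidean building. There is a set $Z$ of Hausdorff dimension at most $m-3$, countable if $m=3$, such that $\omega_u$ has expansions of every degree at each point of $\A(u)\setminus Z$. Moreover, $\A(u)\setminus Z$ is covered by countably many $C^\infty$ submanifolds of dimension $m-2$.
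\end{theorem}

Two examples show the limits of such statements. Let $h$ be a harmonic function for which $\{h<0\}$ is a union of two disjoint open sets. Send these two sets and $\{h>0\}$ to the three legs of a tripod, at distance $|h|$ from the vertex. The resulting map $u$ minimizes energy, because folding the tripod onto $\R$ takes $u$ to $h$, preserves its energy, and does not increase the energy of a competitor.

For $h=x_1^2+x_2^2-2x_3^2$ we get $\Si(u)=\A(u)=\{0\}\times\R^{m-3}$, and no point of this set has an expansion of degree $2$. So the bound $m-3$ in Theorem \ref{thm:exp} is sharp. Next, as in \cite{HHHN}, take $h=x_1x_2+f(y)$, where $f\ge0$ is smooth on $\R^{m-2}$ and $|\Delta f|<2$. It solves the divergence form equation $\Delta h-(\Delta f)\partial_1\partial_2h=0$, so it is harmonic for a smooth metric. Here $\Si(u)=\{0\}\times\{f=0\}$ is an arbitrary closed subset of an $(m-2)$-plane. Thus in Theorem \ref{thm:main} one can only ask that $\Si(u)$ be \emph{contained} in submanifolds. For analytic metrics one may hope that $\Si(u)$ is an analytic submanifold off a closed set of dimension $m-3$; we do not prove this.

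The scheme of expansions, dimension reduction and Whitney extension comes from work on the obstacle problem by Figalli, Ros-Oton and Serra \cite{FRS} and by Franceschini and Zato\'n \cite{FZ}. Blowing up relative to a multivalued cylinder, after merging nearby sheets, follows Simon \cite{Si1} and Krummel and Wickramasekera \cite{KW}. The latter obtain the leading term of a Dirichlet minimizer at $\mathcal H^{m-2}$-almost every branch point. Stanbury \cite{St} transfers their result to $Q$-valued $C^1$ harmonic functions by a null Lagrangian identity, which we use in Lemma \ref{lem:holder}. The difficulty at higher orders is that the sheets of $\omega_u$ separate at different rates, and may branch among themselves on unknown sets. Propositions \ref{prop:tube} and \ref{prop:convex} overcome it.

Both theorems are reduced to statements about multivalued forms in Subsection \ref{subsec:key}.

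\section{Preliminaries}

Throughout, $n=m-2$. We call a set {\bf small} if its Hausdorff dimension is at most $n-1$ and, when $n=1$, it is countable. A countable union of small sets is small.

\subsection{Harmonic Maps into Buildings}

We use Euclidean buildings in the sense of \cite{KL}. Two apartment charts $\R^k\to X$ differ on their overlap by an isometry whose linear part lies in a fixed finite group $W$. A map is {\bf harmonic} if it locally minimizes the energy of \cite{KS}; such maps are locally Lipschitz. A point is {\bf regular} if one of its neighborhoods is mapped into an apartment (a top-dimensional flat, for a complex), and {\bf singular} otherwise.

\begin{theorem}\label{thm:known}
Let $u$ be as in Theorem \ref{thm:exp}.
\begin{enumerate}
\item (\cite[Section 2]{GS}) The order at each $x$ is finite and at least $1$. The mean of $|\nabla u|^2$ on $B_r(x)$ is bounded below by a power of $r$ as $r\to0$, and tends to $0$ if $x\in\A(u)$.
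\item (\cite[Theorem 1.1]{BDM}) $\Si(u)$ is closed and has Hausdorff dimension at most $m-2$.
\item (\cite[Theorem 6.3]{GS}, \cite{Su}, \cite[Section 6]{BDM}) Near a point of order $1$, $u$ maps into a subbuilding $\R^j\times X'$, where $j\geq1$ and $X'$ is a Euclidean building of dimension $k-j$.
\item (\cite{F}) Locally, $\Delta|\nabla u|^2\geq-C|\nabla u|^2$ in the sense of distributions.
\end{enumerate}
\end{theorem}

A locally finite nonpositively curved complex of dimension $k$ is {\bf $F$-connected} if any two adjacent simplices lie in a totally geodesic subcomplex isometric to a subset of $\R^k$. In a link of such a complex, any two simplices lie in a convex spherical subset, so the link is building-like in the sense of \cite{BL}. If the complex is geodesically complete, then so are its links, and they are spherical buildings by \cite[Theorem 1.1]{BL}. The complex is then locally isometric to Euclidean buildings. Theorem \ref{thm:main} is local, so it is enough to treat buildings.

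\subsection{Multivalued Harmonic Forms}

We use the $Q$-valued Sobolev maps of \cite{DS1}, and write $\G$ for the distance between unordered $Q$-tuples. Formulae are read sheet by sheet, and integrals include the sum over the sheets. Multivalued quantities appearing together are components of a single $Q$-valued map.

If $(f,\zeta)$ is bounded and $W^{1,2}$, and $\zeta$ has compact support, then
\begin{equation}\label{eq:null}
\int(\partial_af\,\partial_b\zeta-\partial_bf\,\partial_a\zeta)=0.
\end{equation}
For Lipschitz maps this holds because the graph has no interior boundary \cite[Theorem 2.1]{DS2}. The general case follows by the Lipschitz approximation of \cite{DS1}. Let $p$ denote the position vector. If $(J,\zeta)$ is bounded and $W^{1,2}$, with $\dv J=0$ almost everywhere, it follows that
\begin{equation}\label{eq:div}
\int J\cdot\nabla\zeta=\int\partial_aJ\cdot\nabla\zeta=\int\big((p\cdot\nabla)J\big)\cdot\nabla\zeta=0.
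\end{equation}
The first integral vanishes by the divergence theorem. For the others, apply \eqref{eq:null} to $J^b$ and to $p^bJ^a-p^aJ^b$.

\begin{definition}
A {\bf $Q$-valued harmonic form} is a locally bounded $Q$-valued $1$-form $\omega$ of class $W^{1,2}_{\rm loc}$ with $d\omega=0$ and $\dv_g\omega=0$ almost everywhere.
\end{definition}

\begin{lemma}\label{lem:holder}
There are $\alpha,\epsilon,C>0$, depending on $m,Q$, with the following property. Let $g$ be $\epsilon$-close to the Euclidean metric in $C^1(B_1)$. If $\eta$ is a bounded $Q$-valued $W^{1,2}$ form with $d\eta=0$ and $|\dv_g\eta|\le D$, then
\[
\|\eta\|_{C^{0,\alpha}(B_{1/2})}+\|\nabla\eta\|_{L^2(B_{1/2})}\le C(\|\eta\|_{L^1(B_1)}+D).
\]
\end{lemma}

\begin{proof}
For any form, $|\nabla\eta|^2-|d\eta|^2-(\dv\eta)^2$ is a sum of $2\times2$ minors. By \eqref{eq:null}, its integral over a ball depends only on the trace. For our form, $|\dv\eta|\le C\epsilon|\nabla\eta|+CM$, where $M=\sup|\eta|+D$. Applying the identity to $\eta$ times a cutoff bounds $\nabla\eta$ in $L^2_{\rm loc}$ by $CM$.

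Now compare $\eta$ with a Dirichlet minimizer having the same trace on a ball $B_\rho$. By \cite[Proposition 3.10]{DS1}, there is $C_0<1/(m-2)$ such that, for almost every $\rho$,
\[
(1-C\epsilon^2)\int_{B_\rho}|\nabla\eta|^2\le C_0\rho\int_{\partial B_\rho}|\nabla\eta|^2+CM^2\rho^m.
\]
For small $\epsilon$ this gives Morrey decay, and hence an interior $C^{0,\alpha}$ bound by $CM$. The rescaled estimate holds on every smaller ball, so the usual interpolation argument replaces $\sup|\eta|$ by the $L^1$ norm.
\end{proof}

\begin{assumption}\label{ass}
$U\subset\R^m$ is a ball. On a neighborhood of $\overline U$, $g$ is a smooth metric and $\omega$ is a $Q$-valued harmonic form whose values sum to zero. We take $Q\ge2$ and put $q=Q!$.
\end{assumption}

Except in the proofs of Theorems \ref{thm:main} and \ref{thm:exp}, this assumption is in force from now on.

\subsection{Models and Expansions}

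Write $p=(z,y)\in\C\times\R^n$ and $s=|z|$, and call $\{s=0\}$ the {\bf axis}. Functions of $z^{1/q}$ live on the $q$-fold cover of the complement of the axis. We give $z^{1/q}$ the degree $1/q$.

\begin{definition}
Let $1\le\gamma\in\Zq$. A {\bf model $v$ of degree $\gamma$} at $x\in U$ consists of the following data.
\begin{enumerate}
\item A frame, that is, a linear isometry $O:\R^m\to(T_xU,g)$.
\item Complex polynomials $P_1,\dots,P_Q$ in $z^{1/q},y$, of degree at most $\gamma$, which sum to zero and are permuted by the deck transformations. Whenever $P_i\ne P_l$ we call $(i,l)$ a {\bf pair}, and require
\[
P_i-P_l=c_{il}z^{b_{il}}(1+R_{il}),\qquad c_{il}\neq0,\quad b_{il}>1,
\]
where $R_{il}$ is a polynomial without constant term. We put $\beta=\min b_{il}$, so that $z^\beta$ divides every $P_i$.
\item A polynomial $h:\R^n\to\C$ whose terms have degrees in $[2,\gamma-\beta+1]$.
\end{enumerate}
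If all $P_i$ vanish, we take $h=0$ and write $v=0$.
\end{definition}

Let $\Gamma$ be the submanifold parametrized by $x+O(h(y),y)$. The Gram--Schmidt process applied to the first two vectors of $O$ gives a normal frame of $\Gamma$. The normal exponential map then gives Fermi coordinates $\Psi(z,y)$.

In these coordinates $g$ is Euclidean at the origin. The Gauss lemma gives $\bar zg^{zz}+zg^{z\bar z}=2z$, so $z$ divides the Taylor series of $g^{zz}$. For $\nu>0$, the operator $a\mapsto z^{1-\nu}\Delta_g(z^\nu a)$ therefore acts on formal power series in $z,\bar z,y$. It equals
\[
4(z\partial_z+\nu)\partial_{\bar z}+z\Delta_y
\]
plus terms which do not lower the degree. Solve degree by degree, and within each degree by increasing powers of $\bar z$. Each polynomial $c(y)$ then determines a unique series $a$ in the kernel with $a\equiv c$ modulo $\bar z$.

Put $N=\gamma+2$ and fix an integer $K\geq2N+2$. Let $\Hm(cz^\nu)$ be $z^\nu$ times the truncation of $a$ at degree $K$, and extend $\Hm$ linearly. The {\bf sheets} of the model are $v_i=\Re\Hm P_i$, and $dv=\sum_i\br{dv_i}$. For the Euclidean metric we write $\Hm_0$. Then
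\[
\Hm_0(cz^\nu)=z^\nu\Big(c-\frac{s^2\Delta_yc}{4(\nu+1)}+\cdots\Big)
\]
is harmonic, and we use this formula for $\nu=0$ as well.

The {\bf picture at time $t$} is obtained by pulling back by $p\mapsto\Psi(e^tp)$ and multiplying the metric by $e^{-2t}$. In it we use Euclidean norms and the notation
\begin{gather*}
r=e^t,\qquad\kappa=r^{1/2q},\qquad A=\sqrt{\det g}\,g^{-1},\qquad G=\G(\omega,dv),\\
a_{il}=|c_{il}|r^{b_{il}},\qquad d_{il}(s)=a_{il}s^{b_{il}}.
\end{gather*}
With $\phi=(1-|p|^2)_+^4$, the {\bf excess} and its logarithm are
\[
e_v(t)=\Big(\int G^2\phi+r^{2N}\Big)^{1/2},\qquad\Theta_v(t)=\log e_v(t).
\]
A change of variables gives
\begin{equation}\label{eq:trivial}
e_v(t')\le e^{n(t-t')/2}e_v(t)\qquad(t'\le t).
\end{equation}
We use this without comment to pass between integer and real times.

Constants, including those in $\lesssim$, may depend on $\gamma,g,\omega$. The letter $T$ denotes a sufficiently negative integer. A model is {\bf tame at $t$} if the coefficients of $h$, $P_i$ and $R_{il}$ are at most $e^{-t/2q}$ in modulus. It is then tame at all earlier times.

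If $v$ is tame at $t\le T$, all its data are bounded in the picture at time $t/2$. Rescaling from there to time $t$ shows that, on any fixed ball, $A-I=O(\kappa)$ with all derivatives, $|\omega|+|dv|\lesssim1$, and
\begin{gather}
s^k|\nabla^k(v_i-v_l)|+\kappa^{-1}s^k|\nabla^k\partial_y(v_i-v_l)|\lesssim d_{il}(s)\lesssim s|dv_i-dv_l|,\label{eq:pair}\\
|\Delta_gv_i|+|\partial_y\Delta_gv_i|+s|\nabla\Delta_gv_i|\lesssim\kappa r^N/s.\label{eq:lap}
\end{gather}
For \eqref{eq:lap}, note that $\Delta_g\Hm(cz^\nu)$ is $z^{\nu-2}$ times a smooth function vanishing to order $K$ at the origin.

\begin{definition}\label{def:exp}
A model of degree $\gamma$ is an {\bf expansion} with constant $L\in\mathbb N$ if the coefficients of $h$ and $P_i$ are at most $L$, every pair has $|c_{il}|\geq1/L$, and
\[
e_v(t)\le Le^{(\gamma+1/L)t}\qquad(t\le-L).
\]
A model $w$ of degree $\gamma$ is an {\bf extension} of a model $v$ of degree $\gamma-1/q$ if the $P_i^w-P_i^v$ are homogeneous of degree $\gamma$ and, when $v\ne0$, the frames agree and $h^w-h^v$ is homogeneous of degree $\gamma-\beta+1$. We write $|w|$ for the Euclidean norm of the coefficients of these differences.
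\end{definition}

Increasing $N$ and $K$ changes the excess of an expansion by $O(e^{(\gamma+2)t})$, which only affects $L$. When several degrees occur together, we use the $N$ and $K$ of the largest.

\subsection{The Two Main Steps}\label{subsec:key}

\begin{theorem}\label{thm:step}
Let $1<\gamma\in\Zq$, and suppose that an expansion $v_x$ of degree $\gamma-1/q$ is given at each point of a set $Y\subset U$. For all $x\in Y$ outside a small set, $v_x$ has an extension which is an expansion of degree $\gamma$.
\end{theorem}

\begin{theorem}\label{thm:smooth}
Suppose that at each point of $Y\subset U$ there are expansions $v_x^\gamma$ of all degrees, not all zero, each extending the preceding one. Then $Y$ is covered by countably many $C^\infty$ submanifolds of dimension $n$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
Choose a finite spanning set of linear functionals $\alpha_1,\dots,\alpha_Q$ on $\R^k$ which is invariant under $W$ and under change of sign. On the regular set, $\omega_u=\sum_i\br{d(\alpha_i\circ u)}$ does not depend on the apartment chart. Its sheets are closed and coclosed, they sum to zero, and $|\omega_u|$ is comparable to $|\nabla u|$.

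By Theorem \ref{thm:known}(4), $\Delta|\nabla u|^2$ is a Radon measure. On the regular set it equals $2|\nabla du|^2+O(|\nabla u|^2)$, so $\nabla\omega_u\in L^2_{\rm loc}(\Omega)$. Since $\Si(u)$ is closed and $\mathcal H^{m-1}$-null, $\omega_u$ is a $Q$-valued harmonic form on $\Omega$. By Lemma \ref{lem:holder} it is H\"older continuous. By Theorem \ref{thm:known}(1) it vanishes on $\A(u)$, and nowhere to infinite order.

Work in countably many coordinate balls. The zero model is an expansion of degree $1$ at each point of $\A(u)$. Applying Theorem \ref{thm:step} repeatedly gives expansions of all degrees outside a small set. They are not all zero, so Theorem \ref{thm:smooth} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We induct on the dimension of the building, as in \cite{GS,D}. Constant maps have no singular points, and Theorem \ref{thm:exp} covers $\A(u)$. Near any other point, write $u=(u_1,u_2)$ with values in $\R^j\times X'$. Then $u_2$ is harmonic, and $\Si(u)\subset\Si(u_2)$ there. The inductive hypothesis applies to $u_2$, and countably many such neighborhoods suffice.
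\end{proof}

\subsection{Plan of the Paper}

Section \ref{sec:axis} bounds $G$ near the axis, with a logarithmic gain. In Section \ref{sec:convex} this gain shows that $\Theta_v$ is convex up to summable errors, except at times when the excess is comparable to some $a_{il}$. Section \ref{sec:hom} shows that a model can be improved if the error is homogeneous about $n+1$ independent points. Theorem \ref{thm:step} is proved in Section \ref{sec:step}, and Theorem \ref{thm:smooth} in Section \ref{sec:smooth}.

\section{Estimates near the Axis}\label{sec:axis}

In this section $v$ is tame at $t\le T$, and we work in the picture at time $t$. Put $\ell(s)=\log(2+1/s)$. The difference $\omega-dv$ is formed with an optimal matching of the sheets.

\begin{proposition}\label{prop:tube}
Suppose that
\begin{equation}\label{eq:base}
e_v(t+\tau)\le Ee^\tau\qquad\text{for all }\tau\le3.
\end{equation}
Then $sG\lesssim E/\ell(s)$ on $B_6$. Moreover, for $\sigma$ below a fixed positive constant,
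\begin{equation}\label{eq:tangential}
\int_{B_5\cap\{s<\sigma\}}|\partial_y(\omega-dv)|\lesssim\sigma E\big(\ell(\sigma)^{-1}+\kappa^{1/2}\big).
\end{equation}
\end{proposition}

No separation of the sheets is assumed here. Note that $1/(s\ell(s))$ is locally square integrable. We need a pointwise estimate, and a way to subtract $dv$ from $\omega$ across the region where the sheets cannot be told apart.

\begin{lemma}\label{lem:point}
If $p\in B_{12}$ and $0<\rho\le\min(s/2,1)$, then $G(p)\lesssim\fint_{B_\rho(p)}G+r^N$.
\end{lemma}

\begin{lemma}\label{lem:diff}
There is $c>0$ with the following property. Let $\mu>0$, and suppose that on a ball $B\subset B_{12}$
\begin{equation}\label{eq:label}
sG\le c\,d_{il}(s)\qquad\text{for every pair with }d_{il}(2s)>\mu.
\end{equation}
Define $\rho_{il}$ by $d_{il}(\rho_{il})=\mu$, and let $\Sigma$ be the union of the shells $\{\rho_{il}\le s\le2\rho_{il}\}$. Then there is a bounded $Q$-valued $W^{1,2}$ map $(\eta,F)$ on $B$ with
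\[
d\eta=0,\qquad\dv(A\eta-F)=0,\qquad|\dv(A\eta)|\lesssim\mu/s^2+r^N/s.
\]
Furthermore $\eta=\omega-dv+\vartheta$, where
\begin{gather}
|\vartheta|+\kappa^{-1}|\partial_y\vartheta|\lesssim s^{-1}\sum_{(i,l):\,s\le2\rho_{il}}d_{il}(s)\lesssim\min(\mu/s,1),\label{eq:theta}\\
|F|+|(p\cdot\nabla)F|\lesssim\frac\mu s\mathbf 1_\Sigma+\kappa r^N,\qquad|\partial_yF|\lesssim\kappa\big(\min(\mu/s,1)+r^N\big).\label{eq:F}
\end{gather}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:point}]
By \eqref{eq:pair}, each $|dv_i-dv_l|$ is comparable to a constant on the ball, and this constant bounds the scaled $C^1$ norm of $dv_i-dv_l$. We use only this and \eqref{eq:lap}, and induct on the number of sheets. Let $D$ be the largest of these constants, and let $M$ be the right side of the claim.

Apply Lemma \ref{lem:holder} to $\omega$ with $dv_1$ subtracted from every value. This bounds the scaled $C^{0,\alpha}$ norm of $G$ on the half ball by $C(M+D)$. If $M\geq c'D$, we are done. Otherwise, for small $c'$, interpolation shows that $G$ is a small multiple of $D$ on the half ball. The $dv_i$ fall into two groups at mutual distance at least $D/C$, so $\omega$ splits accordingly. Apply the inductive hypothesis to each part.
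\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:diff}]
Let $\sim_s$ be the equivalence relation generated by declaring $i\sim_sl$ when $P_i=P_l$ or $d_{il}(s)\le\mu$. Let $\pi^0(s)$ be the matrix which averages over its classes. Fix a smooth probability density $\chi$ supported in $(1,2)$, and put
\[
\pi(s)=\int\chi(\lambda)\pi^0(s/\lambda)\,d\lambda,\qquad\tilde v_i=\sum_l\pi_{il}(s)v_l.
\]
For $k\geq1$, $\partial_s^k\pi$ is $O(s^{-k})$ and is supported in $\Sigma$. If $\pi_{il}(s)\ne0$, then $v_i-v_l$ is a sum of differences belonging to pairs $(i',l')$ with $s\le2\rho_{i'l'}$.

If a value $\omega_k$ is matched with $dv_i$, set $\eta_k=\omega_k-d\tilde v_i$. Suppose that $dv_i$ and $dv_l$ are both within $G$ of $\omega_k$ at some point. By \eqref{eq:pair} and \eqref{eq:label}, $i\sim_{2s}l$, and so $\tilde v_i=\tilde v_l$ near that point. Since $\omega$ is continuous, $\eta$ is locally obtained by splitting $\omega$ into parts and subtracting a smooth closed form from each. Very near the axis all indices are equivalent, and $\tilde v_i=0$. Thus $\eta$ is well defined, $W^{1,2}$ and closed. The bounds on $\vartheta=d(v_i-\tilde v_i)$ and on $\dv(A\eta)$ follow from \eqref{eq:pair} and \eqref{eq:lap}.

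Let $\mathcal K$ be the Poincar\'e homotopy operator for the contraction $(z,y)\mapsto(\lambda z,y)$, and put $\sigma_l=*_gdv_l$. These forms vanish on the axis, so $\sigma_l=d\mathcal K\sigma_l+\mathcal Kd\sigma_l$. The $(m-1)$-form $*_g\omega_k-d\sum_l\pi_{il}\mathcal K\sigma_l$ is closed. Subtracting it from $*_g\eta_k$ leaves
\[
\sum_l\big(d\pi_{il}\wedge\mathcal K(\sigma_l-\sigma_i)-(v_l-v_i)*_gd\pi_{il}\big)-\sum_l\pi_{il}\mathcal Kd\sigma_l,
\]
where we used $\sum_ld\pi_{il}=0$. Let $F_k$ be the vector field corresponding to this form under the Euclidean volume form. It depends on $i$ only through the $i$th row of $\pi$, and it vanishes near the axis. The operator $\mathcal K$ gains a factor of $s$, so \eqref{eq:F} follows from \eqref{eq:pair} and \eqref{eq:lap}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tube}]
Put $\epsilon=1/(4qN)$ and let $6\le R\le10$. Suppose that $sG\le\mu_0$ on $B_{R+\epsilon}$, where $\mu_0\geq E$, and put $\delta=\kappa^{1/2}\mu_0$. We claim that
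\begin{equation}\label{eq:claim}
sG\lesssim E/\ell(s)+\delta\qquad\text{on }B_R.
\end{equation}

\emph{Step 1: the tangential components.} Apply Lemma \ref{lem:diff} with $\mu=C\mu_0$. Let $\psi$ be the component of $\eta$ in a direction $y_a$. Since $\eta$ is closed, $\partial_{y_a}\eta=\nabla\psi$. By \eqref{eq:div},
\begin{equation}\label{eq:psi}
\int(A\nabla\psi+V)\cdot\nabla\zeta=0,\qquad V=(\partial_{y_a}A)\eta-\partial_{y_a}F.
\end{equation}
We have $\mu\geq E\geq r^N$, so
\[
|V|\lesssim\kappa\big(\min(\mu/s,1)+r^N\big)\lesssim\kappa(\mu/s)^{1-\epsilon}+\kappa\mu\lesssim\delta s^{\epsilon-1}.
\]

For $1\le k\le Q$, consider the following smoothing of the sum of the $k$ largest values of $\psi$:
\[
U_k=\Phi_k(\psi_1,\dots,\psi_Q)=\delta\log\sum_{|S|=k}\exp(\psi_S/\delta),\qquad\psi_S=\sum_{i\in S}\psi_i.
\]
The function $\Phi_k$ is symmetric and convex. Give each $S$ a probability proportional to $\exp(\psi_S/\delta)$. Then $\Phi_k'(w)$ is the mean of $w_S$, and $\delta\Phi_k''(w,w)$ is its variance.

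Test \eqref{eq:psi} with $\zeta_i=\chi\,\partial_i\Phi_k(\psi)$, where $\chi$ is an ordinary test function. This gives
\begin{align*}
\dv\Big(A\nabla U_k+\sum_i\partial_i\Phi_k\,V_i\Big)&=\sum_{i,l}\partial_{il}\Phi_k\,(A\nabla\psi_i+V_i)\cdot\nabla\psi_l\\
&\geq\tfrac14\Phi_k''(\nabla\psi,\nabla\psi)-C\delta s^{2\epsilon-2}.
\end{align*}
The last term is the divergence of a multiple of $\delta s^{2\epsilon-2}(z,0)$. Hence
\[
\dv(A\nabla U_k+V')=\nu_k\geq\tfrac14\Phi_k''(\nabla\psi,\nabla\psi),\qquad|V'|\lesssim\delta s^{\epsilon-1},
\]
with $\nu_k\in L^1$. A set $S$ carrying the $k$ largest values has probability at least $2^{-Q}$, so it satisfies $|\nabla\psi_S-\nabla U_k|^2\lesssim\delta\nu_k$. Taking differences in $k$, and writing $\nu=\sum_k\nu_k$, we obtain
\begin{equation}\label{eq:gradpsi}
|\nabla\psi|\lesssim\sum_k|\nabla U_k|+(\delta\nu)^{1/2}.
\end{equation}

\emph{Step 2: potential estimates.} Solve $\dv(A\nabla U_k'+V')=0$ on $B_{R+\epsilon}$ with zero boundary values. The gradient bound for Green's function gives $|U_k'|\lesssim\delta$. Caccioppoli's inequality then gives $\sigma\fint_{B_\sigma(y)}|\nabla U'_k|\lesssim\delta$ for points $y$ of the axis with $|y|\le R$, and $\sigma\le\epsilon/10$.

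The function $U_k-U_k'$ is a subsolution, and $\|\psi\|_{L^2}\lesssim E+\kappa\mu\lesssim M:=E+\delta$. The local maximum principle, used with $k=1$ for $\psi$ and $-\psi$, gives $|\psi|\lesssim M$ in the interior. So all the subsolutions $U_k-U_k'$ are bounded by $CM$ there. Restrict $\nu$ to $B_{R+\epsilon/2}$. The Riesz representation gives
\begin{equation}\label{eq:riesz}
\int|p-p'|^{-n}\nu(p')\,dp'\lesssim M\qquad\text{for all }p,
\end{equation}
and $|\nabla(U_k-U_k')|(p)\lesssim M+\int|p-p'|^{-n-1}\nu(p')\,dp'$ on $B_{R+\epsilon/4}$. Using \eqref{eq:gradpsi} and $\sigma(\delta\nu)^{1/2}\le\delta+\sigma^2\nu$, we find
\[
I(y):=\sigma\fint_{B_\sigma(y)}|\nabla\psi|\lesssim\delta+\sigma M+\int\frac{\sigma\,\nu(p')\,dp'}{(\sigma+|y-p'|)^{n+1}}.
\]
We deduce that, for every point $y_0$ of the axis with $|y_0|\le R$,
\begin{equation}\label{eq:gain}
\int_{|y|<R}I(y)|y-y_0|^{1-n}dy\lesssim\delta+E/\ell(\sigma).
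\end{equation}
Indeed, after integration in $y$, the factor multiplying $\nu(p')$ is at most
\[
C\frac{\sigma}{\sigma+s'}|p'-y_0|^{1-n},
\]
where $s'$ is the distance from $p'$ to the axis. If $|p'-y_0|\le\sigma^{1/3}$ or $s'\geq\sigma^{2/3}$, this is at most $C\sigma^{1/3}|p'-y_0|^{-n}$. Otherwise it is at most
\[
\frac C{\ell(\sigma)}\int_{|y|<40}|y-p'|^{-n}|y-y_0|^{1-n}dy.
\]
In both cases \eqref{eq:riesz} applies, and \eqref{eq:gain} follows.

\emph{Step 3: integration along the axis.} Put $\overline G(y)=\sigma\fint_{B_\sigma(y)}G$. Almost everywhere,
\[
|\partial_yG|\le|\partial_y(\omega-dv)|\le|\partial_y\eta|+C\kappa\mu/s.
\]
Thus \eqref{eq:gain}, summed over the directions $y_a$, holds with $|\nabla\overline G|$ in place of $I$. The oscillation of a function on an $n$-ball is bounded by these potentials of its gradient. Since $\overline G(0)\lesssim\sigma E$ by \eqref{eq:base}, we get $\overline G\lesssim\delta+E/\ell(\sigma)$. With $\sigma=2s$, Lemma \ref{lem:point} now gives \eqref{eq:claim} for $s\le\epsilon/20$. For larger $s$, that lemma gives \eqref{eq:claim} directly.

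Finally, start with $\mu_0=C+E$ on $B_{10}$ and apply \eqref{eq:claim} $4qN$ times. As $\kappa^{2qN}=r^N\le E$, we reach $\mu_0\lesssim E$ on $B_9$. One more application gives $sG\lesssim E(\ell(s)^{-1}+\kappa^{1/2})$, and \eqref{eq:gain} gives \eqref{eq:tangential}. If $s\geq r^{N+1}$, then $\kappa^{1/2}\lesssim1/\ell(s)$. If $s<r^{N+1}$, then $sG\lesssim s\lesssim E/\ell(s)$.
\end{proof}

\section{Almost Convexity of the Excess}\label{sec:convex}

For a model $v$, let $\Lambda(t)$ be the smallest of $|t|$ and the numbers $|\log(a_{il}/e_v(t))|$, taken over all pairs at time $t$.

\begin{proposition}\label{prop:convex}
Given $M$, there are $C,\Lambda_0$ such that the following holds. If $v$ is tame at $t<0$, \eqref{eq:base} holds with $E=Me_v(t)$, and $\Lambda(t)\geq\Lambda_0$, then
\[
\Theta_v(t+\tau)+\Theta_v(t-\tau)-2\Theta_v(t)\geq-C\Lambda(t)^{-2}\qquad(0<\tau\le1).
\]
\end{proposition}

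We use this through a maximum principle. Let $I$ be an interval of integers. A {\bf contact time of slope $\lambda$} is a point where $\Theta_v(t)-\lambda t$ attains its maximum over $I$. We call $[\lambda_1,\lambda_2]$ a {\bf gap} if $1<\lambda_1<\lambda_2$ and the interval does not meet $\Zq$.

\begin{lemma}\label{lem:contact}
Given a gap and $M$, there are $T,\Lambda_1$ such that the following holds. Suppose that each slope in the gap has a contact time $t\le T$ at which $v$ is tame, with $t-1,t+3\in I$ and
\begin{equation}\label{eq:left}
e_v(t')\le Me^{t'-t}e_v(t)\qquad\text{for all }t'\le t.
\end{equation}
Then at one of these times some pair satisfies $|\log(a_{il}/e_v(t))|\le\Lambda_1$.
\end{lemma}

\begin{lemma}\label{lem:order}
\begin{enumerate}
\item Given a gap $[\lambda_1,\lambda_2]$, there are $C,T$ with the following property. Let $v$ be tame at an integer $t_1\le T$. Suppose that $a_{il}\geq Ce_v(t)$ for all pairs and all $t\le t_1$, and that $e_v(t)=o(e^{\lambda_2t})$ as $t\to-\infty$. Then $e_v(t)\le Ce^{\lambda_1(t-t_1)}e_v(t_1)$ for $t\le t_1$.
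\item Let $v$ be an expansion, and put $\ord v=\liminf_{t\to-\infty}\Theta_v(t)/t$. For each $\sigma>0$ there is an integer $C(v,\sigma)$ such that, for $t,t'\le-C(v,\sigma)$,
\[
|\Theta_v(t)-\Theta_v(t')-(t-t')\ord v|\le\sigma|t-t'|+C(v,\sigma).
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:convex}]
Write $\Lambda=\Lambda(t)$ and $\mu=C_1E/\Lambda$, with $C_1$ large. Note that $\kappa^{1/2}\lesssim\Lambda^{-2}$. Each pair is either \emph{near}, with $a_{il}\lesssim e^{-\Lambda}E$, or \emph{far}, with $a_{il}\gtrsim e^\Lambda E$.

Near pairs have $d_{il}(2s)<\mu$ on $B_6$. For far pairs, Proposition \ref{prop:tube} gives \eqref{eq:label}: if $s\le e^{-\Lambda/2\gamma}$ then $sG\lesssim E/\Lambda$, and otherwise $d_{il}(s)\gtrsim e^{\Lambda/2}E$. So Lemma \ref{lem:diff} provides $\eta$ and $F$ on $B_6$. Put $f=p\cdot\eta$. As $\eta$ is closed, $\nabla f=\eta+(p\cdot\nabla)\eta$.

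A shell of $\Sigma$ which meets $B_6$ has radius $\rho\lesssim e^{-\Lambda/\gamma}$. Where $s\approx\rho$ we have $|\eta|\lesssim\mu/\rho$, by Proposition \ref{prop:tube} and \eqref{eq:theta}. By Lemma \ref{lem:holder}, the mean of $|\nabla\eta|$ over the shell is $O(\mu/\rho^2)$. By \eqref{eq:tangential}, the mean of $|\partial_y\eta|$ is $O(\mu/\rho)$. Therefore
\begin{equation}\label{eq:shell}
\int_{\Sigma\cap B_5}\frac\mu s\,(|f|+|\nabla f|)\lesssim\mu^2.
\end{equation}
Proposition \ref{prop:tube} and \eqref{eq:theta} also give
\begin{equation}\label{eq:close}
\int_{B_5}\big||\eta|^2-G^2\big|\le\int_{B_5}(2G+|\vartheta|)|\vartheta|\lesssim\mu^2+e^{-\Lambda}E^2\lesssim\mu^2.
\end{equation}

By \eqref{eq:div}, the fields
\begin{equation}\label{eq:fields}
A\eta-F\qquad\text{and}\qquad A\nabla f+\big((p\cdot\nabla)A\big)\eta-F-(p\cdot\nabla)F
\end{equation}
are orthogonal to gradients. Testing the second with $f$ times the square of a cutoff gives $\|\nabla f\|_{L^2(B_4)}\lesssim E$.

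Write $\nabla\phi=-\phi_1p$, and define
\[
H=\int|\eta|^2\phi+r^{2N},\qquad D=\int f^2\phi_1+Nr^{2N},\qquad P=\int|\nabla f|^2\phi+N^2r^{2N}.
\]
Regard these as functions of $\tau\in[-1,1]$, by pulling back $\eta$ and $f$ by $p\mapsto e^\tau p$ and replacing $r$ by $re^\tau$. Differentiation gives
\[
H'=2\int\eta\cdot\nabla f\,\phi+2Nr^{2N},\qquad D'=-2\int f\nabla f\cdot\nabla\phi+2N^2r^{2N}.
\]
Test both fields in \eqref{eq:fields} with $f\phi$. By \eqref{eq:F} and \eqref{eq:shell}, the terms involving $F$, $A-I$ and $\nabla A$ are $O(\mu^2+\kappa E^2)$. Together with the Cauchy--Schwarz inequality, this yields
\begin{equation}\label{eq:ode}
H'=2D+O(\mu^2),\qquad D'=2P+O(\mu^2),\qquad(H')^2\le4HP.
\end{equation}

We have $H,D,P\lesssim E^2$. Wherever $H\gtrsim E^2$, it follows that
\[
(\log H)'=2D/H+O(\Lambda^{-2}),\qquad(D/H)'\geq-C\Lambda^{-2}.
\]
By \eqref{eq:close}, $H(\tau)=e_v(t+\tau)^2+O(\mu^2)$, so $H\gtrsim E^2$ on $[0,1]$. In particular $D/H$ is bounded at $0$. For large $\Lambda_0$, a continuity argument with the last display extends $H\gtrsim E^2$ to $[-1,1]$. Integrating the display proves the proposition.
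\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:contact}]
Suppose that the conclusion fails, and let $\mathcal T$ be the set of the given contact times. At each $t\in\mathcal T$, \eqref{eq:left} and the contact property give \eqref{eq:base} with $E\lesssim e_v(t)$. The slopes for which $t$ is a contact time lie in
\[
[\Theta_v(t+1)-\Theta_v(t),\ \Theta_v(t)-\Theta_v(t-1)].
\]
By Proposition \ref{prop:convex}, therefore, $\lambda_2-\lambda_1\le C\sum_{t\in\mathcal T}\Lambda(t)^{-2}$.

The difference quotient of $\Theta_v$ between two points of $\mathcal T$ lies in the gap, whereas $\log a_{il}$ has slope $b_{il}\in\Zq$. So, for each pair, the values of $\log(a_{il}/e_v)$ at distinct points of $\mathcal T$ are separated by a fixed positive amount. The sum is then at most $C(\Lambda_1^{-1}+|T|^{-1})$. This is a contradiction when $\Lambda_1$ and $|T|$ are large.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:order}]
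For (1), take $I=(-\infty,t_1]$. Every slope in the gap has a contact time, and \eqref{eq:left} holds there because the slope exceeds $1$. By Lemma \ref{lem:contact}, one of these times exceeds $t_1-3$. This gives the estimate.

For (2), put $\lambda=\ord v$. It exceeds the degree of $v$, so $a_{il}/e_v\to\infty$ for all pairs. Part (1), with a gap just below $\lambda$, gives the required lower bound on $\Theta_v(t)-\Theta_v(t')$ for $t'<t$. It also gives \eqref{eq:left} for some $M$.

Now take a gap $[\lambda_1,\lambda_2]\subset(\lambda,\lambda+\sigma)$, and $T$ sufficiently negative. The function $\Theta_v(t)-\lambda_1t$ is unbounded above as $t\to-\infty$. Choose an integer $T'\le T-3$ where it exceeds its values at $T-2,T-1,T$. Suppose that $\Theta_v(t)-\Theta_v(t')>\lambda_2(t-t')$ for some integers $t'<t\le T'$. Then, for $I=[t',T]$, all contact times with slopes in the gap lie in $[t'+1,T-3]$. This contradicts Lemma \ref{lem:contact}.
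\end{proof}

\section{Comparison with Homogeneous Forms}\label{sec:hom}

We consider sequences of models $v_j$ of degree at most $\gamma$, times $t_j\to-\infty$ and numbers $E_j\gtrsim e^{Nt_j}$. We always assume that, for each $k$, $v_j$ is tame at $t_j+k$ for large $j$. We pass to subsequences freely, work in the picture at time $t_j$, and often omit $j$. In particular, the exponents $b_{il}$ and the classes $S$ of indices with equal $P_i$ do not depend on $j$.

If $v_j\ne0$, let $a$ be the largest modulus of a coefficient of $z^\beta$ in the rescaled $P_i$. Then $v_i/a\to\Re(c_iz^\beta)$, and $c_i\ne c_l$ exactly when $b_{il}=\beta$.

\begin{definition}
The sequence is {\bf separated} if $a_{il}/E_j\to\infty$ for every pair. It is {\bf bounded} if $e_{v_j}(t_j+k)=O(E_j)$ for each $k$. For $1<\lambda\le\gamma$, it is {\bf $\lambda$-balanced} if for each $\sigma>0$ there is $C_\sigma$ such that, for each $k$ and all large $j$,
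\[
e_{v_j}(t_j+\tau)\le C_\sigma E_je^{\lambda\tau+\sigma|\tau|}\qquad(\tau\le k).
\]
\end{definition}

For a bounded separated sequence, Lemma \ref{lem:point} shows that on compact subsets of the cover $\omega$ splits into $|S|$-valued parts $\omega_S$ close to $dv_S$. By Lemma \ref{lem:holder}, $(\omega_S-dv_S)/E_j$ converges locally uniformly, with local $W^{1,2}$ bounds, to a limit $\zeta_S$. The limit is closed and coclosed, by lower semicontinuity of convex integrals \cite{DFS}. We call $\zeta=(\zeta_S)$ the {\bf blow-up}. A form is {\bf homogeneous of degree $\lambda$} if pulling it back by $p\mapsto\rho p$ multiplies it by $\rho^\lambda$.

\begin{lemma}\label{lem:blow}
The blow-up of a separated $\lambda$-balanced sequence is homogeneous of degree $\lambda$. Moreover $e^{Nt_j}=o(E_j)$, and $G/E_j\lesssim1/(s\ell(s))$ on bounded sets. In particular, $e_{v_j}(t_j)^2/E_j^2\to\int|\zeta|^2\phi$.
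\end{lemma}

The next two lemmas describe how models vary.

\begin{lemma}\label{lem:vary}
Let $v_j\ne0$ and $E_j=o(a)$. Form $v_j^+$ by adding $E_j\chi_{i,j}$ to the rescaled $P_i$, and $(E_j/a)\xi_j$ to the rescaled $h$. Here $\chi_{i,j}\to\chi_i$ are homogeneous of degree $\gamma$ and divisible by $z^\beta$, and $\xi_j\to\xi$ are homogeneous of degree $\gamma-\beta+1$. If $\gamma=\beta$, the linear change of $h$ is made by a small rotation of the frame. Then
\[
(v_i^+-v_i)/E_j\to\Re\Hm_0(\chi_i-\beta c_iz^{\beta-1}\xi)
\]
smoothly away from the axis, and $\G(dv^+,dv)^2/E_j^2$ does not concentrate on the axis.
\end{lemma}

Let $\mathcal P_b$ be the space of finite sums of terms $\Re(z^\nu B)$, where $b\le\nu\in\Zq$ and $B$ is a polynomial in $z,\bar z,y$.

\begin{lemma}\label{lem:compare}
Let $v_j$ and $v_j'$ be bounded separated sequences with the same $t_j,E_j$, based at points at distance $O(e^{t_j})$. Either both are zero, or the following holds. In the picture of $v_j$, the submanifold $\Gamma'$ is, on bounded sets, a graph of height $O(E_j/a)$ over the axis. The sheets can be labelled so that the classes and the exponents $b_{il}$ agree, and
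\[
(v_i'-v_i)/E_j\to J_i=B_i-\Re(\beta c_iz^{\beta-1}\xi(y)),
\]
where $\xi$ is a polynomial, $B_i\in\mathcal P_\beta$, and $B_i-B_l\in\mathcal P_{b_{il}}$ for every pair.
\end{lemma}

\begin{proposition}\label{prop:rigid}
For $k=0,\dots,n$, let $v_j^k$ be separated $\lambda$-balanced sequences with the same $t_j,E_j$, based at points $x_j^k$. Suppose that the vectors $e^{-t_j}(x_j^k-x_j^0)$, $k\geq1$, have linearly independent limits.
\begin{enumerate}
\item If $\lambda\notin\Zq$, then $e_{v_j^0}(t_j)=o(E_j)$.
\item If $\lambda=\gamma$, there are models $v_j^+$ with $e_{v_j^+}(t_j)=o(E_j)$. If $v_j^0\ne0$, they are obtained from $v_j^0$ as in Lemma \ref{lem:vary}. If $v_j^0=0$, their rescaled polynomials are $O(E_j)$ multiples of $z^\gamma$, in a suitable frame.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Lemma \ref{lem:blow}]
Since $N>\lambda$, letting $\tau$ be large in the balancing condition gives $e^{Nt_j}=o(E_j)$. Proposition \ref{prop:tube}, at the times $t_j+k$, gives the bound on $G$. By dominated convergence,
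\[
e_{v_j}(t_j+\tau)^2/E_j^2\to H_\infty(\tau)=e^{-n\tau}\int|\zeta|^2\phi(e^{-\tau}p).
\]
Suppose that $\zeta\ne0$. Wherever $H_\infty>0$, Proposition \ref{prop:convex} applies with $\Lambda\to\infty$. Hence $H_\infty$ is positive everywhere and $\log H_\infty$ is convex. The convex function $\log H_\infty-2\lambda\tau$ is at most $2\sigma|\tau|+C_\sigma'$ for every $\sigma$, so it is constant.

By \eqref{eq:ode}, the nonnegative functions $E_j^{-2}\int|\nabla f-\lambda\eta|^2\phi$ of $\tau$ converge, as distributions, to
\[
\tfrac14H_\infty''-\lambda H_\infty'+\lambda^2H_\infty=0.
\]
On compact sets away from the axis, $\eta$ consists of the forms $\omega_S-dv_S$ for large $j$. So $((p\cdot\nabla)\eta-(\lambda-1)\eta)/E_j\to0$ in $L^2$ there. Integration along rays shows that $\zeta$ is homogeneous.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:vary}]
Consider Fermi coordinates along a small graph $z=\xi'(y)$, depending smoothly on $\xi'$ and equal to the given ones for $\xi'=0$. Since the metrics tend to the Euclidean metric, the new chart is
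\[
\Psi'=\mathrm{id}+(\xi'(y),O(\|\xi'\|))+o(\|\xi'\|),
\]
where $\|\cdot\|$ is a $C^k$ norm with $k$ large. So if $V_j/a\to cz^\beta$ smoothly away from the axis, then
\begin{equation}\label{eq:shift}
V_j\circ(\Psi')^{-1}=V_j-a\beta cz^{\beta-1}\xi'+o(a\|\xi'\|).
\end{equation}

In the present case $a\xi'/E_j\to\xi$. The metric in the new chart differs from the old one by $O(E_j/a)$. Hence the change in $\Hm P_i$ caused by the change of metric, divided by $E_j$, tends to $c_iz^\beta\bar zB$ for some polynomial $B$. The limit in the lemma is thus the real part of
\[
\Hm_0\chi_i+c_iz^{\beta-1}(-\beta\xi+z\bar zB).
\]
This complex function is harmonic, since \eqref{eq:lap} also holds for $\Hm P_i$. By uniqueness of the formal solution, its second term is $-\Hm_0(\beta c_iz^{\beta-1}\xi)$.

Finally, $|\nabla dv|\lesssim as^{\beta-2}$, and the chart moves by $O(E_j/a)$ in $C^1$. So, for large $j$, the $L^2$ norm of $\G(dv^+,dv)$ on a bounded part of $\{s<\sigma\}$ is $O(E_j(\sigma+\sigma^{\beta-1}))$.
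\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:compare}]
We have $\G(dv,dv')=O(E_j)$ in $L^2_{\rm loc}$. By separation, if one model is zero then so is the other. Otherwise $dv/a$ and $dv'/a$ have the same limit, which vanishes exactly on the axis. So $\Gamma'$ is a graph $z=\xi'(y)$ with $\xi'\to0$. Separation also matches the classes of $v$ and $v'$, with $dv_i'-dv_i=O(E_j)$ away from the axis. The forms $(dv_i-dv_l)/a_{il}$ and $(dv_i'-dv_l')/a_{il}$ have the same limit, so the exponents agree.

Let $\Psi'$ be the chart in \eqref{eq:shift}. It differs from the chart of $v'$ by a reparametrization of $\Gamma'$ and a change of normal frame. All these maps have bounded derivatives at time $t_j/2$, and we take their Taylor expansions to degree $K$. Up to errors $O(r^{K/2})=o(E_j)$, the function $\xi'$ is then a polynomial of bounded degree. Up to the same errors, $B_i'=v_i'\circ\Psi'-v_i$ lies in a fixed finite-dimensional subspace of $\mathcal P_\beta$, with $B_i'-B_l'\in\mathcal P_{b_{il}}$. By \eqref{eq:shift},
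\[
v_i'-v_i=B_i'-a\Re(\beta c_iz^{\beta-1}\xi')+o(a\|\xi'\|+E_j).
\]
The linear map $(B,\xi)\mapsto\big(d(B_i-\Re(\beta c_iz^{\beta-1}\xi))\big)_i$ is injective, because $B_i=O(s^\beta)$, $\beta>1$, and some $c_i$ is nonzero. Hence $\|B'\|+a\|\xi'\|\lesssim E_j$, and we pass to the limit.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
Suppose first that the models are nonzero. By Lemma \ref{lem:compare}, the rescaled base points converge to affinely independent points $y^0=0,y^1,\dots,y^n$ of the axis. The blow-ups satisfy $\zeta_S^k=\zeta_S^0-dJ_S^k$, with $J^k$ as in that lemma. By Lemma \ref{lem:blow}, $\zeta^k$ is homogeneous about $y^k$. We split $\zeta_S^k$ into its average and its average-free part.

\emph{The average-free part.} It does not depend on $k$, so it is homogeneous about every $y^k$, and therefore invariant under translations along the axis. As it is closed, its $y$-components have zero gradient. They vanish, since $\lambda\neq1$. What remains is a closed, coclosed, homogeneous form in the $z$-plane. Its $dz$-coefficient $\zeta_z$ satisfies the Cauchy--Riemann equation, so along circles $\partial_{\arg z}\zeta_z=\sqrt{-1}(\lambda-1)\zeta_z$. Taking Sobolev selections along a circle, we see that this part equals
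\[
\sum_{i\in S}\br{d\Re(c_i'z^\lambda)}.
\]
Going once around the axis permutes the $Q$ sheets, and the order of this permutation divides $q$. So the $c_i'$ vanish unless $\lambda\in\Zq$.

\emph{The average.} It equals $du_S^k$, where $u_S^k$ is harmonic on the cover and homogeneous of degree $\lambda$ about $y^k$. By Lemma \ref{lem:blow}, it has locally finite energy up to the axis. Separation of variables shows that such a function, centered at $0$, is $\Re\Hm_0$ of a unique homogeneous polynomial in $z^{1/q},y$ whose coefficient of $z^0$ is real. It too vanishes unless $\lambda\in\Zq$. This proves (1).

Let $\lambda=\gamma$. Since $u^0-u^k-J^k$ is constant, Euler's identities give
\[
y^k\cdot\nabla u^0=\big(\gamma-(p-y^k)\cdot\nabla\big)J^k+\text{constant}.
\]
The operator on the right preserves the form of $J$ described in Lemma \ref{lem:compare}. The $y^k$ span the axis. So for each direction $y_a$ there is a polynomial $\xi_a$ such that, for every pair,
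\[
\partial_{y_a}(u_i^0-u_l^0)=\text{constant}-\Re\big(\beta(c_i-c_l)z^{\beta-1}\xi_a\big)+O(s^{b_{il}}).
\]
The constant vanishes by homogeneity, as $\gamma>1$. Expand $u_i^0-u_l^0$ in powers of $s$. For $b<b_{il}$, the coefficient of $s^b$ is a homogeneous polynomial in $y$ of degree $\gamma-b>0$. Euler's identity recovers it from its $y$-derivatives. With $\xi=\sum_ay_a\xi_a/(\gamma-\beta+1)$, we conclude that
\[
u_i^0-u_l^0=-\Re\big(\beta(c_i-c_l)z^{\beta-1}\xi\big)+O(s^{b_{il}}).
\]

Adding the two parts, we obtain
\[
\zeta_S^0=\sum_{i\in S}\br{d\Re\Hm_0(\chi_i-\beta c_iz^{\beta-1}\xi)},
\]
where the $\chi_i$ are homogeneous of degree $\gamma$. The difference $\chi_i-\chi_l$ is divisible by $z^{b_{il}}$ for a pair, and is a multiple of $z^\gamma$ within a class. By uniqueness of this representation, the $\chi_i$ sum to zero and are compatible with the deck transformations. Thus the $v_j^+$ of Lemma \ref{lem:vary}, formed with these $\chi_i$ and $\xi$, are models. Lemmas \ref{lem:blow} and \ref{lem:vary} give $e_{v_j^+}(t_j)=o(E_j)$.

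If the models are zero, all the blow-ups are the limit of $\omega/E_j$. This limit is average-free and homogeneous about $n+1$ affinely independent points. Choose the frame so that these points span the axis. The argument for the average-free part then proves both claims.
\end{proof}

\section{Raising the Degree of an Expansion}\label{sec:step}

Fix $\gamma>1$ and $L$, and let constants depend on $L$. An extension $w$ is {\bf allowed at $t$} if $|w|\le e^{-t/3q}$.

Let $v$ be an expansion of degree $\gamma-1/q$ with constant $L$, and let $w$ be an extension allowed at $t\le T$. Then $w$ is tame at $t+k$ once $t\le T(k)$, and
\begin{equation}\label{eq:norm}
\begin{gathered}
e_w(t)\lesssim e_v(t+1)+|w|e^{\gamma t},\qquad e_v(t)\lesssim e_w(t+1)+|w|e^{\gamma t},\\
|w|e^{\gamma t}\lesssim e_v(t)+e_w(t).
\end{gathered}
\end{equation}
These are immediate if $v=0$. Otherwise, argue by contradiction and use Lemma \ref{lem:vary} with $E=\max(|w|e^{\gamma t},e^{Nt})$. The distinct sheets of $v$ are separated by much more than $E$, and the limit in that lemma vanishes only when $(\chi,\xi)=0$.

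Let $\mathcal E_L$ be the family of expansions of degree $\gamma-1/q$ with constant $L$ and $\ord v\geq\gamma$. By Lemma \ref{lem:order}(1), uniformly in this family,
\begin{equation}\label{eq:almost}
e_v(t)\le C_\sigma e^{(\gamma-\sigma)t}\qquad\text{for every }\sigma>0.
\end{equation}
For an extension $w$ of a member of $\mathcal E_L$, put $\theta_w(t)=\Theta_w(t)-\gamma t$.

\begin{proposition}\label{prop:slow}
For each $\sigma>0$ there are $C,T$ such that, if $w$ extends a member of $\mathcal E_L$ and is allowed at $t\le T$, then
\[
\theta_w(t')\le\theta_w(t)+\sigma(t-t')+C\qquad(t'\le t).
\]
\end{proposition}

\begin{proposition}\label{prop:dich}
Let $v_j\to v$ in $\mathcal E_L$, meaning that base points, frames and coefficients converge. Suppose that no extension of $v$ is an expansion of degree $\gamma$. Let $t_j\to-\infty$ be integers, and let $w_j$ extend $v_j$, with $|w_j|\le e^{-t_j/4q}$. Then a subsequence of $w_j$ is $\gamma$-balanced, with $E_j=e_{w_j}(t_j)$.
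\end{proposition}

The proofs use {\bf merging}. Suppose that extensions $w_j$ are allowed at $t_j$, and that $E_j\lesssim e^{(\gamma-1/3q)t_j}$. Along a subsequence, each ratio $a_{il}/E_j$ is bounded or tends to infinity. Pairs with $b_{il}<\gamma$ are of the second kind, since $|c_{il}|\geq1/L$. For pairs of the first kind, $P_i-P_l=c_{il}z^\gamma$. These pairs, together with equality, define an equivalence relation, and we replace each $P_i$ by its average over its class.

The result is a separated sequence of extensions $\hat w_j$, with $|\hat w_j|\le|w_j|$ and the same charts. For each $k$ and large $j$,
\begin{equation}\label{eq:merge}
e_{\hat w_j}(t_j+\tau)\le e_{w_j}(t_j+\tau)+CE_je^{\gamma\tau}\qquad(\tau\le k).
\end{equation}

Both propositions rest on the next lemma, which deals with the times left over by Lemma \ref{lem:contact}.

\begin{lemma}\label{lem:bend}
Assume Proposition \ref{prop:slow} for extensions with fewer than $Q'$ distinct sheets. Let $w_j$ be extensions of members of $\mathcal E_L$ with $Q'$ distinct sheets. Let $I_j$ be intervals of integers with right endpoints $T_j\le0$, at which $w_j$ is allowed. Let $\epsilon_k\to0$ be nonzero numbers of one sign. Then the following is impossible.

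For each $k$ and all large $j$, every slope between $\gamma+\epsilon_k$ and $\gamma+2\epsilon_k$ has a contact time $t$ with $t-1\in I_j$, satisfying \eqref{eq:left} with a fixed $M$; and for each $k$, the least distance from these times to $T_j$ tends to infinity with $j$.
\end{lemma}

\begin{proof}
We may assume that $|\epsilon_k|<1/2q$. Write $\theta_j=\theta_{w_j}$. For each $k$, Lemma \ref{lem:contact} gives contact times $t_j^k$ at which some $a_{il}$ is comparable to the excess, with constants depending on $k$. By \eqref{eq:norm} and \eqref{eq:almost}, the excess is $O(e^{(\gamma-1/3q)t})$, so this pair has $b_{il}=\gamma$. Therefore
\[
\theta_j(t_j^k)=\log|c_{il}|+O_k(1).
\]
After taking a diagonal subsequence in $j$ and a subsequence in $k$, the pair is always the same. Between $t_j^k$ and $t_j^1$, the difference quotient of $\theta_j$ has modulus at least $\min(|\epsilon_1|,|\epsilon_k|)$. Hence $t_j^k-t_j^1$ is bounded for each $k$.

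Put $t_j=t_j^1$ and $E_j=e_{w_j}(t_j)$. The contact property at $t_j^k$ gives, for large $j$,
\[
\theta_j(t_j+\tau)\le\theta_j(t_j)+2|\epsilon_k|\tau+C_k\qquad(0\le\tau\le T_j-t_j).
\]
Now merge. The models $\hat w_j$ have fewer than $Q'$ distinct sheets. They are $\gamma$-balanced: for $\tau\geq0$ by the last display and \eqref{eq:merge}, and for $\tau\le0$ by Proposition \ref{prop:slow}. By Lemma \ref{lem:blow}, their blow-up is homogeneous of degree $\gamma$.

The limits of $(dw_i-d\hat w_i)/E_j$ are also homogeneous of degree $\gamma$. By dominated convergence, $e_{w_j}(t_j+\tau)/E_j\to e^{\gamma\tau}$. So $\theta_j(t_j\pm1)-\theta_j(t_j)\to0$. This is impossible, since $t_j$ is a contact time whose slope differs from $\gamma$ by at least $|\epsilon_1|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:slow}]
We induct on the number of distinct sheets; at the first step the assumption of Lemma \ref{lem:bend} is vacuous. We may take $\sigma<1/q$. If the claim fails, there are $w_j$, allowed at integers $T_j\to-\infty$, and integers $t_j'<T_j$ with
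\[
\theta_j(t_j')\geq\theta_j(T_j)+\sigma(T_j-t_j')+j.
\]
Take $I_j=(-\infty,T_j]$ and $-\sigma\le\epsilon<0$. By \eqref{eq:norm} and \eqref{eq:almost}, $\theta_j(t)-\epsilon t\to-\infty$ as $t\to-\infty$. So the slope $\gamma+\epsilon$ has a contact time, and \eqref{eq:left} holds there. The maximum of $\theta_j(t)-\epsilon t$ exceeds its value at $T_j$ by at least $j$. By \eqref{eq:trivial}, the distance from the contact time to $T_j$ tends to infinity, uniformly in $\epsilon$. This contradicts Lemma \ref{lem:bend}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dich}]
Proposition \ref{prop:slow} gives the required bound for $\tau\le0$. Along a subsequence, $\theta_j(t_j+\tau)-\theta_j(t_j)$ has a limit in $(-\infty,\infty]$ for each positive integer $\tau$. It suffices to show that none of these limits is positive. Suppose that one is.

Fix $T$ so that Proposition \ref{prop:slow} gives \eqref{eq:left} at allowed times below $T$. Let $T_j$ be the largest integer not exceeding $T$ at which $w_j$ is allowed, and let $I_j=[t_j,T_j]$. The bound on $|w_j|$ gives $T_j-t_j\to\infty$. For all small $\epsilon>0$ and large $j$, the left endpoint is not a contact time of slope $\gamma+\epsilon$.

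By Lemma \ref{lem:bend}, there is therefore an $\epsilon>0$ such that, along a subsequence, some slope in $[\gamma+\epsilon,\gamma+2\epsilon]$ has a contact time at bounded distance from $T_j$. It follows that
\begin{equation}\label{eq:decay}
\theta_j(t)\le\theta_j(T_j)+\epsilon(t-T_j)+C\qquad(t_j\le t\le T_j).
\end{equation}

Suppose that $T_j\to-\infty$. Then $|w_j|$ is comparable to $e^{-T_j/3q}$. By \eqref{eq:norm} and \eqref{eq:almost}, for each fixed $\tau\le0$ and large $j$, we have $|\theta_j(T_j+\tau)-\log|w_j||\le C$, with $C$ independent of $\tau$. This contradicts \eqref{eq:decay}.

So $T_j$ and $|w_j|$ are bounded along a subsequence, and $w_j$ converges to an extension $w$ of $v$. By \eqref{eq:decay}, $e_w(t)=O(e^{(\gamma+\epsilon)t})$. Thus $w$ is an expansion, contrary to the hypothesis.
\end{proof}

The independent points required in Proposition \ref{prop:rigid} come from the following form of dimension reduction.

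\begin{lemma}\label{lem:select}
Let $\varpi$ be any map from $Y\subset\R^m$ to a separable metric space. For each $x\in Y$ outside a small set, there are integers $t_j\to-\infty$ and points $x_j^1,\dots,x_j^n\in Y$ such that $\varpi(x_j^k)\to\varpi(x)$, and the vectors $e^{-t_j}(x_j^k-x)$ have linearly independent limits.
\end{lemma}

\begin{proof}
Let $V$ range over a countable base. Let $Y_{V,\epsilon}$ consist of those $x\in\varpi^{-1}(V)$ such that, for all small $r$, the set $\varpi^{-1}(V)\cap B_r(x)$ lies within $\epsilon r$ of an $(n-1)$-plane through $x$. By the covering lemma of \cite[Section 3.4]{Si2}, its dimension is at most $n-1+o(1)$ as $\epsilon\to0$. If $n=1$ and $\epsilon<1/2$, it is discrete. Hence $\bigcap_\epsilon\bigcup_VY_{V,\epsilon}$ is small.

For any other $x\in Y$, there is $\epsilon>0$ with the following property. For each basic $V$ containing $\varpi(x)$, there are arbitrarily small $r$ for which we can choose $n$ points of $\varpi^{-1}(V)\cap B_r(x)$, each at distance at least $\epsilon r$ from the affine span of $x$ and the earlier ones. Let $V$ shrink to $\varpi(x)$, round $\log r$ to an integer, and take a subsequence.
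\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:step}]
Dividing $Y$ into countably many parts, we may assume that all $v_x$ have the same constant $L$. We may also assume that either $\ord v_x<\gamma$ throughout $Y$, or $\ord v_x\geq\gamma$ throughout $Y$. Apply Lemma \ref{lem:select} to
\[
\varpi(x)=\big(v_x,\ \ord v_x,\ (C(v_x,1/i))_{i\geq1}\big),
\]
where the last entry comes from Lemma \ref{lem:order}(2) and lies in $\mathbb N^{\mathbb N}$. Let $x$ be outside the exceptional set, take the resulting $t_j$ and $x_j^k$, and put $x_j^0=x$. Write $v_j^k$ for the given expansion at $x_j^k$.

Suppose that $\lambda=\ord v_x<\gamma$. Then $\gamma-1/q<\lambda<\gamma$. Put $E_j=\max_ke_{v_j^k}(t_j)$. The sequences $v_j^k$ are separated, by Definition \ref{def:exp}. They are $\lambda$-balanced, because $\varpi(x_j^k)\to\varpi(x)$. Relabel so that the maximum is attained at $k=0$. Proposition \ref{prop:rigid}(1) gives $E_j=o(E_j)$, so this case does not occur.

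Thus all $v_j^k$ lie in $\mathcal E_L$. Suppose that no extension of $v_x$ is an expansion. Among the extensions of $v_j^k$ allowed at $t_j$, choose $w_j^k$ with excess at $t_j$ at most twice the infimum. The model $v_j^k$ is itself a competitor, so \eqref{eq:norm} and \eqref{eq:almost} give $|w_j^k|\lesssim e^{-t_j/5q}$. Put
\[
E_j=\max_ke_{w_j^k}(t_j)\lesssim e^{(\gamma-1/5q)t_j},
\]
and relabel so that the maximum is attained at $k=0$.

By Proposition \ref{prop:dich}, all the sequences $w_j^k$ are $\gamma$-balanced with these $E_j$. By \eqref{eq:merge}, so are the merged sequences, which are separated. Proposition \ref{prop:rigid}(2) produces extensions $w_j^+$ of $v_j^0$ with excess $o(E_j)$ at $t_j$. They are allowed at $t_j$, since $|w_j^+|\le|w_j^0|+CE_je^{-\gamma t_j}$. This contradicts the choice of $w_j^0$.
\end{proof}

\section{Smooth Rectifiability}\label{sec:smooth}

To obtain $C^\infty$ submanifolds, we need one countable decomposition on whose pieces the expansions of \emph{all} degrees are uniformly controlled.

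\begin{proof}[Proof of Theorem \ref{thm:smooth}]
The number of distinct sheets of $v_x^\gamma$ is nondecreasing in $\gamma$, so it is constant from some degree $\gamma_0$ on. Dividing $Y$ into countably many parts, we may assume that $\gamma_0$ is the same for all $x$, and that the $v_x^{\gamma_0}$ have a common constant $L$. The pairs of $v_x^\gamma$, and their $c_{il}$ and $b_{il}\le\gamma_0$, do not change for $\gamma\geq\gamma_0$.

We claim that for each $\gamma\geq\gamma_0$ the $v_x^\gamma$ have a common constant. Assume this for $v=v_x^{\gamma-1/q}$, and put $w=v_x^\gamma$. Both models have extensions which are expansions. So \eqref{eq:norm} gives $e_v=O(e^{\gamma t})$ and $e_w=O(e^{(\gamma+1/q)t})$, with constants which may depend on $x$. All constants below are independent of $x$.

By \eqref{eq:almost}, $e_v(t)\lesssim e^{(\gamma-1/4q)t}$. Let $t_*$ be the largest integer not exceeding $T$ at which $w$ is allowed. For $t\le t_*$, \eqref{eq:norm} gives $e_w(t)\lesssim e^{(\gamma-1/3q)t}$, which is much smaller than every $a_{il}$. Lemma \ref{lem:order}(1) now gives
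\begin{equation}\label{eq:uniform}
e_w(t)\lesssim e^{(\gamma+1/2q)(t-t_*)}e^{(\gamma-1/3q)t_*}\qquad(t\le t_*).
\end{equation}
If $t_*<T$, then $|w|\gtrsim e^{-t_*/3q}$, and the last inequality of \eqref{eq:norm} yields
\[
1\lesssim e^{(t-t_*)/2q}+e^{t_*/3q-t/4q}\qquad(t\le t_*).
\]
Taking $t_*-t$ to be a large constant, we find $1\lesssim e^{t_*/12q}$. So $t_*$ is bounded below. Hence $|w|$ is bounded, and \eqref{eq:uniform} proves the claim.

Let $\Gamma_x^\gamma$ be the submanifold of $v_x^\gamma$. For $x,x'\in Y$, $r=|x-x'|$ and $\gamma>\gamma_0$, consider the two models at time $\log r$, with $E=r^\gamma$. Along any sequence with $r\to0$, they are bounded and separated. By Lemma \ref{lem:compare} and a contradiction argument, there are $C_\gamma,r_\gamma>0$ such that
\begin{equation}\label{eq:whitney}
\Gamma_{x'}^\gamma\cap B_{4r}(x)\ \text{lies within}\ C_\gamma r^{\gamma-\gamma_0+1}\ \text{of}\ \Gamma_x^\gamma\qquad(r\le r_\gamma).
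\end{equation}

Subdivide $Y$ once more, so that it has small diameter and the tangent planes $T_x\Gamma_x^{\gamma_0}$ are close to a fixed $n$-plane $\Pi$. By \eqref{eq:whitney} with $\gamma=\gamma_0+1$, the projection $\pi$ onto $\Pi$ is bi-Lipschitz on $Y$. Near $x$, the submanifold $\Gamma_x^\gamma$ is the graph over $\Pi$ of a smooth function, whose derivatives are bounded uniformly in $x$ for each $\gamma$.

Let $H_x^k$ be the Taylor polynomial of degree $k$ of this function at $\pi x$. It is the same for all $\gamma\geq\gamma_0+k$, because later extensions change $h$ only in degrees above $k$. By \eqref{eq:whitney}, $|H_x^k-H_{x'}^k|\le C_kr^{k+1}$ on a ball of radius comparable to $r$ about $\pi x'$. Equivalence of norms on polynomials gives
\[
|\nabla^i(H_x^k-H_{x'}^k)(\pi x')|\le C_k|\pi x-\pi x'|^{k+1-i}\qquad(0\le i\le k).
\]
When $r$ is not small, this inequality follows from the uniform bounds.

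The jets therefore extend continuously to the closure of $\pi(Y)$, where they satisfy Whitney's compatibility conditions of every order. By the extension theorem \cite{W}, they are the jets of one $C^\infty$ map $\Pi\to\Pi^\perp$. Its graph contains $Y$.
\end{proof}

\end{document}
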